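\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{{\Q_p}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\chibar}{\overline\chi}
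\newcommand{\sigmabar}{\overline\sigma}
\newcommand{\Ubar}{\overline U}
\newcommand{\Rbar}{\overline R}
\newcommand{\cbar}{{\overline c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{De Rham lifts of prescribed wild inertial type}
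\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Qp$ be finite, with residue field of order $q$, and let $\rbar:G_K\to\GL_n(\Fpbar)$. For all regular Hodge--Tate weights and every inertial type that is non-scalar on wild inertia, we decide whether $\rbar$ has a de Rham lift with these invariants. The determinant is the only obstruction, apart from one explicit family in dimension two. No hypothesis is made on $p$, $n$, $K$ or $\rbar$. We also show that lifts of any regular weight can be chosen to become crystalline over a fixed extension of degree $p(q-1)$, the same for all $n$, and that this degree is minimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Qp$ whose residue field $k$ has $q$ elements, and let $\rbar:G_K\to\GL_n(\Fpbar)$ be continuous. A de Rham lift of $\rbar$ with regular Hodge--Tate weights has a Hodge type $\lambda$ and an inertial type $\tau$. To say which pairs $(\lambda,\tau)$ occur is to say which of the potentially semistable deformation rings of \cite{Kis08} are nonzero. This is the local input needed to change the weight, and the level at $p$, of an automorphic form.

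Gee, Herzig, Liu and Savitt \cite{GHLS} gave partial answers. When $\rbar$ is Fontaine--Laffaille, or more generally peu ramifi\'ee, they constructed potentially diagonalisable lifts of every Hodge type which become crystalline over an extension of $K$ depending on $n$ \cite[Cor.~2.1.11, 2.3.4]{GHLS}. They expected the hypothesis on $\rbar$ to be superfluous. For $p\nmid 2n$ they converted any regular potentially diagonalisable lift into a lift of Hodge type $0$, again crystalline over a field that grows with $n$ \cite[Thm.~3.1.2]{GHLS}. They could prescribe $\tau$ when $K/\Qp$ is unramified and $\rbar$ has a crystalline lift of a suitable small Serre weight \cite[Thm.~3.1.5]{GHLS}.

Emerton and Gee have since shown that every $\rbar$ has a potentially diagonalisable crystalline lift of some regular weight \cite[Thm.~6.4.4]{EG}. For $p\nmid 2n$, Emerton and Pa\v{s}k\=unas \cite{EP} produce many supercuspidal lifts of fixed Hodge type, with $\tau$ allowed to vary; see also \cite{FS}. For a given pair $(\lambda,\tau)$, the Breuil--M\'ezard conjecture \cite{BM} predicts an answer in terms of the Serre weights of $\rbar$. Its potentially crystalline form in Hodge type $0$ is proved for $n=2$, $p>2$ in \cite{GK}, and for $n=3$, $p\ge5$ in \cite{BLL}.

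We settle the existence question, in all dimensions, for all wild types. Here $\tau$ is \emph{wild} if wild inertia does not act by scalars. All representations of type $(\lambda,\tau)$ have the same determinant on $I_K$: it is $\det\tau$ times a crystalline character determined by $\lambda$. We say that $\rbar$ is \emph{compatible} with $(\lambda,\tau)$ if this character lifts $\det\rbar|_{I_K}$.

Call $\tau$ \emph{exceptional} if $n=2$ and $\tau=\chi\oplus\chi'$, where Frobenius interchanges $\chi$ and $\chi'$, and $\chi'/\chi$ has order $p$ and Swan conductor $1$. Call the triple $(\rbar,\lambda,\tau)$ \emph{exceptional} if in addition
\begin{itemize}
\item $\lambda_{\kappa,1}=\lambda_{\kappa,2}$ for every embedding $\kappa$, and
\item $\rbar$ is tr\`es ramifi\'ee, and $I_K$ acts on its stable line by the reduction of $\chi\xi_\lambda$, where $\xi_\lambda$ is a crystalline character of weights $(\lambda_{\kappa,1})_\kappa$.
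\end{itemize}

\begin{ithm}\label{thmA}\emph{(Thm.~\ref{thm:main})}
Let $p$, $K$, $n$, $\rbar$ and the Hodge type $\lambda$ be arbitrary, and let $\tau$ be a wild inertial type. Then $\rbar$ has a de Rham lift of type $(\lambda,\tau)$ if and only if $\rbar$ is compatible with $(\lambda,\tau)$ and the triple $(\rbar,\lambda,\tau)$ is not exceptional. If $\tau$ is multiplicity free, the lift is potentially crystalline.
\end{ithm}

Thus for $n\ge3$ only the determinant matters. Without a condition on multiplicities one cannot always make the lift potentially crystalline (Proposition~\ref{prop:counter}). Tame types behave quite differently, since for them the question is bound up with the weight part of Serre's conjecture.

Our second result removes the hypotheses from the first two results of \cite{GHLS} quoted above, and finds the smallest degree of a field that serves for all $n$.

\begin{ithm}\label{thmB}\emph{(Thm.~\ref{thm:field}, Prop.~\ref{prop:pd})}
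Let $K'/K$ be a finite abelian extension whose ramification index is divisible by $p(q-1)$.
\begin{enumerate}
\item Every $\rbar$, of any dimension, has a lift of any given Hodge type that becomes crystalline over $K'$.
\item After replacing $K'$ by a tamely ramified extension depending only on $n$, the lift may be chosen potentially diagonalisable.
\end{enumerate}
Conversely, if any finite extension $K'/K$ satisfies \emph{(1)} for $n=2$ and Hodge type $0$, then $p(q-1)$ divides $e(K'/K)$.
\end{ithm}

For $K=\Qp$ one may take $K'=\Qp(\zeta_{p^2})$. We make no claim about the potential diagonalisability of the lifts in Theorem~\ref{thmA} or Theorem~\ref{thmB}(1).

To see why wild ramification helps, take $K=\Qp$, $n=2$ and $p>2$. Let $\psi\ne1$ be a character with trivial reduction. A class in $H^1(G_K,\omega)$ lifts to $H^1(G_K,\eps\psi)$ exactly when it is orthogonal to the leading term of $\psi-1$, an element of the plane $H^1(G_K,\Fpbar)$. Unramified $\psi$ give only one line in this plane, and this is the source of the peu ramifi\'ee condition. The unramified twists of one ramified character of order $p$ give all the other lines. In general this idea lifts a dense set of points of the Emerton--Gee stack, and Theorem~\ref{thmB}(1) follows because having a lift of a given type is a closed condition.

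For Theorem~\ref{thmA} we must pass from these ordinary lifts to an arbitrary wild type. As in \cite{GHLS}, we use congruences between automorphic forms. For $\GL_2$ this approach to supercuspidal types goes back to Khare \cite{Kha}, and the reductions of types that it needs are well known (cf.~\cite{BM}); for discrete series types of $\GL_n$ see also \cite{Dot}. In Section~\ref{sec:types} we show that the reduction of a non-exceptional wild type is a positive combination of \emph{all} the Deligne--Lusztig characters of some torus that have the correct central character.

In Section~\ref{sec:global} we construct the congruences. The usual globalisation of $\rbar$ requires $p\nmid 2n$. We avoid it by patching at a representation induced from a character, of large prime dimension $N$, and recovering $\GL_n$ as a Levi factor of $\GL_N$ by means of an ordinary projector of the kind used in \cite{Ger,BD}. The induced representation only sees the semisimplification of $\rbar$, but $\rbar$ itself reappears on a curve in the special fibre of the local deformation ring. Because $N$ is odd and prime to $p$, the case $p=2$ is much simpler than in \cite{Tho}.

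\subsection{Notation and conventions}

\subsubsection{Galois representations}
Let $\varpi$ be a uniformiser of $K$, with $v_K(\varpi)=1$. Let $K_d/K$ be unramified of degree $d$, with residue field $k_d$. We identify characters of $W_K$ and of $K^\times$ so that uniformisers correspond to geometric Frobenius elements, and write $\rec$ for the local Langlands correspondence. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$ and reduction $\omega$. We write $\cO$ for the integers of a sufficiently large finite extension of $\Qp$, with uniformiser $\varpi_\cO$ and residue field $\F$.

A \emph{Hodge type} $\lambda$ consists of integers $\lambda_{\kappa,1}\ge\dots\ge\lambda_{\kappa,n}$ for each $\kappa:K\hookrightarrow\Qpbar$. An \emph{inertial type} is a representation $\tau:I_K\to\GL_n(\Qpbar)$ with open kernel that extends to $W_K$. A de Rham representation $r$ has \emph{type} $(\lambda,\tau)$ if $\HT_\kappa(r)=\{\lambda_{\kappa,i}+n-i\}_i$ and $\WD(r)|_{I_K}\cong\tau$. No condition is put on the monodromy operator. Every mod $p$ character has a lift of tame type with any given weights, namely a crystalline character times a Teichm\"uller lift.

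A two-dimensional $\rbar$ is \emph{tr\`es ramifi\'ee} if it is a twist of an extension of $1$ by $\omega$ whose class in $K^\times\otimes\Fpbar$ lies outside $\cO_K^\times\otimes\Fpbar$. We call $\rbar$ \emph{maximally nonsplit} if it has a unique composition series and the factors are characters.

\subsubsection{The Emerton--Gee stack}
We use the following facts about the stack $\cX_n$ of \cite{EG}, whose $\Fpbar$-points are the $n$-dimensional $\rbar$.
\begin{itemize}
\item[(X1)] $\cX_{n,\red}$ is of finite type and equidimensional. Each irreducible component has a dense open set of maximally nonsplit points, and $\det\rbar|_{I_K}$ is constant on the component \cite[Thm.~5.5.12, 6.5.1]{EG}.
\item[(X2)] Fix labelled Hodge--Tate weights and an inertial type. The $\rbar$ with a potentially semistable (resp.\ potentially crystalline) lift having these invariants are the points of a closed $p$-adic formal substack, for which Kisin's rings are versal. If the weights are regular, these points form a union of irreducible components of $\cX_{n,\red}$. Otherwise they form a locus of smaller dimension \cite[Prop.~4.8.10, Thm.~4.8.12, 4.8.14]{EG}.
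\end{itemize}

\subsubsection{Representations of $\GL_n(k)$}
A \emph{Serre weight} is an irreducible $\Fpbar$-representation of $\GL_n(k)$. Let $\mathcal R$ be the free abelian group on the Serre weights. A finite-dimensional smooth $\Qpbar$-representation $\sigma$ of $\GL_n(\cO_K)$ has a reduction $\sigmabar\in\mathcal R$. We call $\sigma$ \emph{typical} for $\tau$ if $\rec(\pi)|_{I_K}\cong\tau$ for every irreducible smooth representation $\pi$ of $\GL_n(K)$ with $\Hom_{\GL_n(\cO_K)}(\sigma,\pi)\ne0$.

Let $\mathsf G$ be a product of general linear groups over extensions of $k$, and $T$ a maximal torus. We write $R_T^{\mathsf G}(\theta)$ for the Deligne--Lusztig character, \emph{with the sign that makes its degree positive}. We extend it linearly in $\theta$, and omit $\mathsf G$ when it is $\GL_n(k)$. It is compatible with parabolic induction, and
\begin{equation}\label{eq:St}
\St_{\mathsf G}\cdot R_T^{\mathsf G}(\theta)=\Ind_T^{\mathsf G}\theta
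\end{equation}
\cite[Prop.~7.3, 8.2]{DL}. The Steinberg character is nonzero exactly on the semisimple elements, so for a character $\nu$ of the centre $k^\times$ we obtain
\begin{equation}\label{eq:all}
\Rbar_T(\Ind_{k^\times}^T\nu)=q^{-n(n-1)/2}\Ind_{k^\times}^{\GL_n(k)}\overline\nu .
\end{equation}
Every Serre weight of central character $\overline\nu$ has positive multiplicity in \eqref{eq:all}.

\section{Local existence and non-existence of lifts}

\subsection{Ordinary lifts}\label{sec:ord}
Let $A$ be a complete local Noetherian $\cO$-algebra with residue field $\F$, and $X$ a finite free $A$-module with a continuous action of $G_K$. The cohomology of $X$ is computed, compatibly with base change, by a complex
\[
A^{h^0}\longrightarrow A^{h^1}\overset{d}{\longrightarrow}A^{h^2},\qquad h^i=\dim H^i(G_K,X\otimes_A\F).
\]
Given a class $\cbar\in H^1(G_K,X\otimes_A\F)=\F^{h^1}$, choose a lift $c\in\cO^{h^1}$ and put
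\[
A_\cbar=A[[x_1,\dots,x_{h^1}]]/(d(c+x)).
\]
A $\Zpbar$-point of $A_\cbar$ gives a specialisation of $X$ and a lift of $\cbar$ to its cohomology.

\begin{defn}
A representation $r:G_K\to\GL_n(\Zpbar)$ is \emph{generic ordinary} of Hodge type $\lambda$ if it is upper triangular, its diagonal characters $\chi_i$ are de Rham with $\HT_\kappa(\chi_i)=\{\lambda_{\kappa,n+1-i}+i-1\}$, and $\WD(\chi_i)\ne\WD(\chi_j\eps)$ for all $i,j$.
\end{defn}

Such an $r$ is potentially semistable by \cite[Prop.~1.28]{Nek}. The last condition forces the monodromy to vanish, so $r$ is potentially crystalline, of inertial type $\bigoplus_i\WD(\chi_i)|_{I_K}$.

\begin{lem}\label{lem:ord}
Let $\rbar$ be maximally nonsplit. Let $\chi_1,\dots,\chi_n$ be de Rham lifts of its diagonal characters, with weights as above, such that each $\chi_i(\chi_{i+1}\eps)^{-1}$ is ramified. Then $\rbar$ has a generic ordinary lift with diagonal characters $\chi_i\psi_i$, where the $\psi_i$ are unramified.
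\end{lem}

\begin{proof}
By induction, let $U$ be such a lift of the subrepresentation $\Ubar$ of dimension $n-1$. Take $A=\cO[[t]]$, let $\psi_t$ be unramified with $\psi_t(\varpi)=1+t$, put $X=U\otimes(\chi_n\psi_t)^{-1}$, and let $\cbar$ be the class of $\rbar$. Genericity excludes a finite set $B$ of values of $t$, which we may suppose lie in $\varpi_\cO\cO$. We need a $\Zpbar$-point of $A_\cbar$ with $t\notin B$.

Since $\Ubar$ has a unique maximal subrepresentation, Tate duality gives $h^2\le1$. The case $h^2=0$ is clear. Otherwise $d=(f_1,\dots,f_{h^1})$, and $A_\cbar$ is cut out by the non-unit $\Phi=\sum_j(c_j+x_j)f_j(t)$.

If all the $f_j$ vanish at $t=b$, then by duality $\chi_n\psi_b\eps$ is a quotient of $U[1/p]$. Its weights force it to be $\chi_{n-1}\psi_{n-1}$, contrary to hypothesis. If all the $f_j$ are divisible by $\varpi_\cO$, then $\chibar_n\psi_t\omega$ is a quotient of $\Ubar\otimes\F((t))$, which is impossible for a character of infinite order. So $\Phi$ is coprime to $\varpi_\cO\prod_{b\in B}(t-b)$ in the factorial ring $A[[x]]$. This element is therefore not nilpotent in $A_\cbar$, and the required point exists.
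\end{proof}

\begin{cor}\label{cor:ord}
Let $\eta$ be a ramified character of $G_K$ of order $p$. A maximally nonsplit $\rbar$ has a generic ordinary lift of any given Hodge type, whose inertial type is a sum of characters, each a tame character of $\cO_K^\times$ times a power of $\eta$.
\end{cor}

\begin{proof}
Choose lifts $\chi_i$ of tame type. For $i=2,\dots,n$ in turn, multiply $\chi_i$ by $\eta$ if $\chi_{i-1}(\chi_i\eps)^{-1}$ is unramified. Now apply Lemma~\ref{lem:ord}.
\end{proof}

\subsection{Tr\`es ramifi\'ee representations}
The first part of the next result is classical.

\begin{prop}\label{prop:tres}
\emph{(1)} If a tr\`es ramifi\'ee $\rbar$ has a lift of Hodge type $0$ that becomes crystalline over $K'$, then $p\mid e(K'/K)$.

\emph{(2)} If $(\rbar,\lambda,\tau)$ is exceptional, then $\rbar$ has no de Rham lift of type $(\lambda,\tau)$.
\end{prop}

\begin{proof}
Let $L/K$ be finite. A lattice in a crystalline representation of $G_L$ with weights in $\{-1,0\}$ is the Tate module of a $p$-divisible group over $\cO_L$, by \cite[Cor.~2.2.6]{Kis06} and scheme-theoretic closure. Suppose that its reduction has as a subquotient the extension of $\Z/p$ by $\mu_p$ with Kummer class $a\in L^\times$. This extension acquires a finite flat model $0\to\cH_1\to\cH\to\cH_2\to0$. By \cite{TO},
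\[
\cH_1=\Spec\cO_L[y]/(y^p-by),\qquad b\mid p,\quad v_L(b)\equiv v_L(p)\pmod{p-1},
\]
and $v_L(b)=v_L(p)$ only if $\cH_1$ is multiplicative. The fibre of $\cH$ over $1\in\cH_2(\cO_L)$ is an $\cH_1$-torsor. It is thus the spectrum of an order of discriminant $(b^p)$ in $L'=L[x]/(x^p-a)$. Writing $\partial$ for the $v_K$-valuation of the different, we conclude that if $L'$ is a field, then
\begin{equation}\label{eq:diff}
\partial(L'/L)\le v_K(b).
\end{equation}
Note that a tr\`es ramifi\'ee extension of $\F$ by $\F(1)$ has such a subquotient with $a$ a uniformiser: pull back along $\F_p\subset\F$ and push out along a suitable linear form.

(1) Suppose that $p\nmid e(K'/K)$. Over an extension $L/K'$ of degree prime to $p$, the representation $\rbar\otimes\omega$ is a tr\`es ramifi\'ee extension of $1$ by $\omega$. For a uniformiser $a$ of $L$ we have $\partial(L'/L)>v_K(p)$, contradicting \eqref{eq:diff}.

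(2) Let $r$ be a lift. As $\WD(r)$ is irreducible, $r$ is potentially crystalline with a single Frobenius slope. A twist of $r|_{G_{K_2}}$ has weights $\{-1,0\}$ and type $1\oplus\chi'/\chi$, and lifts a tr\`es ramifi\'ee extension of $1$ by $\omega$. It becomes crystalline over a totally ramified cyclic extension $L/K_2$ of degree $p$ and conductor $2$. The resulting $p$-divisible group is isoclinic of slope $1/2$, so $\cH_1$ is not multiplicative, and $v_K(b)\le v_K(p)-(p-1)/p$.

We may take $a$ to be a uniformiser of $K_2$. Put $L_a=K_2(a^{1/p})$. Then
\[
\partial(L/K_2)=\frac{2(p-1)}p<v_K(p)+\frac{p-1}p=\partial(L_a/K_2).
\]
In particular $L\not\cong L_a$, so $L'=LL_a$ is a field. By \eqref{eq:diff}, $\partial(L'/K_2)\le\partial(L_a/K_2)$, so $L'/L_a$ is unramified. Comparing ramification indices, $L'/L$ is unramified too. The two displayed differents are then equal, a contradiction.
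\end{proof}

\subsection{Lifts that are crystalline over a fixed field}

\begin{thm}\label{thm:field}
Let $K'/K$ be finite. If $K'/K$ is abelian and $p(q-1)\mid e(K'/K)$, then every $\rbar$ has a lift of any given Hodge type that is crystalline over $K'$. Conversely, if every two-dimensional $\rbar$ has a lift of Hodge type $0$ that is crystalline over $K'$, then $p(q-1)\mid e(K'/K)$.
\end{thm}

\begin{proof}
Under the first hypothesis, class field theory shows that the tame characters of $\cO_K^\times$ are trivial on $I_{K'}$, as is some ramified character $\eta$ of order $p$. Only finitely many $n$-dimensional inertial types are trivial on $I_{K'}$, so by (X2) the $\rbar$ with a lift as required form a closed set. It contains the maximally nonsplit points by Corollary~\ref{cor:ord}, hence all points by (X1).

For the converse, $p\mid e(K'/K)$ by Proposition~\ref{prop:tres}(1). Moreover $\omega\det\rbar$ must be trivial on $I_{K'}$ for every two-dimensional $\rbar$. This character can have order $q-1$ on $I_K$, so $q-1\mid e(K'/K)$.
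\end{proof}

\begin{rem}
Regularity is needed. By (X2), for irregular Hodge--Tate weights no finite extension $K'$ works for all $\rbar$.
\end{rem}

The following standard lemma will also be used in Section~\ref{sec:global}.

\begin{lem}\label{lem:slopes}
Let $\rho$ be a de Rham representation of $G_K$ with weights $h_{\kappa,1}<\dots<h_{\kappa,N}$. Let $D$ be a summand of dimension $n<N$ of the semisimple representation $\WD(\rho)^{\sss}$ of $W_K$, with $v_K(\det D(\varpi))=\sum_\kappa\sum_{i\le n}h_{\kappa,i}$. Then $\rho$ has a subrepresentation $\rho'$ with weights $h_{\kappa,1},\dots,h_{\kappa,n}$ and $\WD(\rho')^{\sss}\cong D$.
\end{lem}

\begin{proof}
Let $s_1\le\dots\le s_N$ be the valuations of the Frobenius eigenvalues, and $H_i=\sum_\kappa h_{\kappa,i}$. Weak admissibility gives $\sum_{i\le j}s_i\ge\sum_{i\le j}H_i$ for all $j$, and the hypothesis forces equality for $j=n$. Hence $s_n\le H_n<H_{n+1}\le s_{n+1}$, and $D$ is the part of slopes at most $s_n$. The corresponding subobject of the filtered module is stable under monodromy and descent data. Its Hodge number is at least $\sum_{i\le n}H_i$, which is its Newton number. So it is admissible, with the stated weights.
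\end{proof}

The next proof adapts the induction of \cite[\S6.3]{EG}. The new point is the use of $\eta$ in place of a gap between Hodge--Tate weights.

\begin{prop}\label{prop:pd}
Let $K'/K$ be abelian with $p(q-1)\mid e(K'/K)$. There is a finite tamely ramified extension $K''/K'$, depending only on $n$, such that every $\rbar$ of dimension at most $n$ has a potentially diagonalisable lift of any given Hodge type that is crystalline over $K''$.
\end{prop}

\begin{proof}
Let $\eta$ be as in the proof of Theorem~\ref{thm:field}. By \cite[Lem.~2.1.12]{GHLS} we can choose $K''$ so that each irreducible representation of dimension at most $n$ has a lift, with any given weights, that becomes a sum of crystalline characters over $K''$.

Now let $\rbar$ be an extension of an irreducible $\overline\alpha$ by $\Ubar\ne0$, with class $\cbar$. Choose such a lift $\alpha$ of $\overline\alpha$ with the largest of the prescribed weights. By induction, lift $\Ubar$ with the remaining weights. Let $\Spec A$ be a geometrically irreducible component through this lift of the potentially crystalline lifting ring. All of its points $U_y$ are potentially diagonalisable and crystalline over $K''$.

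We claim that, after possibly replacing $\alpha$ by $\alpha\eta$, no $U_y$ has a nonzero map to $\alpha\eps$. Such a map can exist only if $\alpha\eps$ is a character having the top weights of $U_y$. For a de Rham character $\beta$ with these weights, consider the locus in $\Spec A[1/p]$ where an unramified twist of $\beta$ is a quotient of $U_y$. It is Zariski closed, by properness of projective space. It is open in the $p$-adic topology, by Lemma~\ref{lem:slopes} and the local constancy of the slopes on each $I_K$-isotypic part of $\WD(U_y)$. So it is empty or everything. By regularity $U_y$ has at most one quotient character with these weights, so the locus is empty for one of $\beta=\alpha\eps$, $\alpha\eta\eps$. This proves the claim.

Apply Section~\ref{sec:ord} to $X=\Hom(\alpha,U_A)$. The locus in $\Spec A/\varpi_\cO$ where $H^2(G_K,X)$ has fibre dimension at least $j$ has codimension at least $j$. For trivial inertial type this is \cite[Thm.~6.1.1]{EG}. Its proof pulls back a bound on the reduced Emerton--Gee stack along the versal morphism to the special fibre of the crystalline stack, so by (X2) it applies to any inertial type. It follows that
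\[
\dim A_\cbar/\varpi_\cO\le\dim A-1+h^1-h^2<\dim A_\cbar ,
\]
the second inequality holding because $A_\cbar$ is defined by $h^2$ equations. Thus $\rbar$ lifts to an extension of $\alpha$ by some $U_y$.

The representation $X_y[1/p]$ has negative weights and $H^0=H^2=0$, so $H^1_f=H^1$ by counting dimensions. The extension is therefore crystalline over $K''$. It is potentially diagonalisable because its graded pieces are \cite[\S1.4]{BLGGT}.
\end{proof}

\section{Reductions of wild types}\label{sec:types}

\subsection{Positive functionals}

\begin{defn}
A homomorphism $\mu:\mathcal R\to\Z$ is \emph{positive} if it is nonnegative on every Serre weight, and on $\Rbar_T(\theta)$ for every maximal torus $T$ and every character $\theta$ of $T$.
\end{defn}

The second condition is not automatic, because $R_T(\theta)$ is only a virtual representation. We will obtain it from the following lemma. Write $K(c)=1+\varpi^cM_n(\cO_K)$, and use the same notation in other dimensions.

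\begin{lem}\label{lem:pos}
If $\pi$ is parabolically induced from an essentially square-integrable representation, then $\langle\pi^{K(1)},R_T(\theta)\rangle\ge0$.
\end{lem}

\begin{proof}
The $K(1)$-invariants of an essentially square-integrable representation are zero or a generalised Steinberg representation (see \cite{SZ}). So $\pi^{K(1)}$ is zero or is parabolically induced from an irreducible generic representation $\gamma$ of a Levi subgroup $\sL$. By the Mackey formula, the parabolic restriction of $R_T(\theta)$ is a sum of characters $R^{\sL}_{T'}(\theta')$. Each has inner product $0$ or $1$ with $\gamma$ by \cite[Thm.~10.7]{DL}.
\end{proof}

The rest of this section proves the next proposition. If $\tau=\chi\oplus\chi'$ is exceptional, then $\chibar=\chibar'$ is a character of $k^\times$. We write $\xi$ for its Teichm\"uller lift, and $\St_\xi=\St\otimes(\xi\circ\det)$.

\begin{prop}\label{prop:types}
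Let $\tau$ be wild, and let $\nu$ be the restriction of $\det\tau$ to $k^\times\subset\cO_K^\times$. There is a representation $\sigma_\tau$, typical for $\tau$, with the following properties.
\begin{enumerate}
\item If $\tau$ is not exceptional, then $\mu(\sigmabar_\tau)>0$ for every positive $\mu$ that is nonzero on some Serre weight of central character $\overline\nu$.
\item If $\tau$ is exceptional, then $\sigmabar_\tau$ contains every Serre weight of central character $\overline\nu$ other than $\overline{\St}_\xi$.
\end{enumerate}
\end{prop}

Let $H\supset k^\times$ be a finite abelian group. A nonzero representation of $H$ (or its character) is \emph{full} if $k^\times$ acts through one character and every extension of that character to $H$ occurs. Fullness is preserved by induction, by restriction, and by tensoring with a nonzero representation on which $k^\times$ acts by scalars.

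\begin{lem}\label{lem:Delta}
Let $d=mf$ and $T=k_d^\times\subset\GL_m(k_f)\subset\GL_d(k)$. For $e\ge1$, the function $\Delta=\St_{\GL_d(k)}^e/\St_{\GL_m(k_f)}$ on $T$ is the character of a representation of $T/k^\times$. It is full if $ef>1$ and $d\ne2$. If $d=2$, then $\Delta=D^{e-m+1}$, where $D$ is the sum of the nontrivial characters of $T/k^\times$; moreover $D^2$ is full.
\end{lem}

\begin{proof}
For $1\le j<d/2$ let $D_j$ be the permutation character of $T$ on $k_d$, with $t$ acting as $t^{1-q^j}$. For even $d$ put $D_{d/2}=\Ind_{k_{d/2}^\times}^T1-1$. If $k(t)=k_a$, then
\[
\St_{\GL_d(k)}(t)=(-1)^{d-d/a}q^{d(d/a-1)/2}=\prod_{1\le j\le d/2}D_j(t).
\]
The same formula over $k_f$ expresses $\St_{\GL_m(k_f)}$ as the product over those $j$ divisible by $f$. So $\Delta$ is a product of the $D_j$. If $ef>1$ and $d\ge3$, it has the factor $D_1$, which contains the orbit $T/k^\times$. The case $d=1$ is trivial. If $d=2$, then $D_1=D$ and $D^2=(q-1)\Ind_{k^\times}^T1+1$.
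\end{proof}

\subsection{Semisimple types}
The irreducible $\pi$ with $\rec(\pi)|_{I_K}\cong\tau$ form a Bernstein component. It is attached to a decomposition $K^n=V_1\oplus\dots\oplus V_\ell$ and supercuspidal representations $\pi_i$ of $\GL(V_i)$. Write $\tau=\bigoplus\tau_i$ accordingly. We need the following results of Bushnell and Kutzko, valid for all $p$.

\begin{itemize}
\item[(T1)] \cite[(6.2.1), (8.4.1)]{BK93} Each $\pi_i$ contains a maximal simple type $(J_i,\Lambda_i)$. There are a field $E_i\subset\End(V_i)$, of ramification index $e_i$ and residue degree $f_i$ over $K$, and an $\cO_{E_i}$-lattice $L_i\subset V_i$ of rank $m_i$, such that $J_i=\GL_{\cO_{E_i}}(L_i)J_i^1$. Here $J_i^1$ is a normal pro-$p$ subgroup acting trivially on each $\varpi_{E_i}^aL_i/\varpi_{E_i}^{a+1}L_i$, and $J_i/J_i^1=\GL_{m_i}(k_{f_i})$. We have $\Lambda_i=\Lambda_i'\otimes\varrho_i$ with $\varrho_i$ an irreducible cuspidal representation of $J_i/J_i^1$. If $E_i=K$, then $\pi_i$ is a twist of a representation of depth zero.
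\item[(T2)] \cite{BK99} (see also \cite{SS}) The pair $(\prod J_i,\bigotimes\Lambda_i)$ has a cover $(J,\Lambda)$, which is a type for the component. In particular $J$ has an Iwahori decomposition, with Levi part $\prod J_i$, for every ordering of the $V_i$. The representation $\Lambda$ extends $\bigotimes\Lambda_i$ and is trivial on the unipotent parts.
\end{itemize}

Put $W_i=L_i/\varpi_{E_i}L_i$ and $d_i=m_if_i$. Let $\fj_{ii}$ be the $\cO_K$-span of $J_i$. It is an order whose only simple module is $W_i$. For $i\ne j$ let $\fj_{ij}$ be the lattice of $x\in\Hom(V_j,V_i)$ with $1+x\in J$.

\begin{lem}\label{lem:order}
The sum $\fJ=\bigoplus\fj_{ij}$ is an order containing $J$. Its simple modules are the $W_i$, and $\fJ$ acts on $W_i$ through the block $\fj_{ii}$.
\end{lem}

\begin{proof}
Let $g\in J$, and take its Iwahori decomposition for an ordering beginning with $i,j$. This shows that $g_{ii}\in J_i$ and $g_{ij}=g_{ii}x$, where $x$ is the $(i,j)$ block of the upper unipotent factor. Decomposing that factor with $i$ and $j$ interchanged shows that $1+x\in J$. So $J\subset\fJ$. Applying this to products $(1+x)(1+y)$ shows that $\fJ$ is a ring.

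For $i\ne j$, $x\in\fj_{ij}$, $y\in\fj_{ji}$ and $g\in J_i$, we also get $1+gxy\in J_i$. If $xyw\ne0$ for some $w\in W_i$, we could choose $g$ with $gxyw=-w$, a contradiction. Thus $\fj_{ij}\fj_{ji}$ kills $W_i$. If a simple $\fJ$-module has nonzero $i$-th component, that component is simple over $\fj_{ii}$, hence is $W_i$. Then $\sum_{j\ne i}\fj_{ji}W_i$ is a proper submodule, so it vanishes.
\end{proof}

Choose a maximal periodic chain of $\fJ$-stable lattices. Let $\mathfrak A\supset\fJ$ be its hereditary order, with radical $\fP=\bigoplus\fP_{ij}$. Put $Q=1+\fP$ and $J^1=J\cap Q$. After conjugation, $\mathfrak A\subset M_n(\cO_K)$, and we define
\[
\sigma_\tau=\Ind_J^{\GL_n(\cO_K)}\Lambda .
\]
This is typical for $\tau$. By Lemma~\ref{lem:order}, each $W_i$ occurs $e_i$ times in a period of the chain. The image of $J$ in $\sL=\mathfrak A^\times/Q=\prod\GL_{d_i}(k)^{e_i}$ is the diagonally embedded group $\sM=\prod\GL_{m_i}(k_{f_i})$.

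Let $T_i=k_{d_i}^\times$. We have maximal tori $T=\prod T_i\subset\sM$ and $T'=\prod T_i^{e_i}\subset\sL$, and we lift $T$ to a subgroup of $\prod J_i$. Write $\bigotimes\varrho_i=R_T^{\sM}(\theta)$, with $\theta$ regular. Let $X$ be the product of the Brauer characters of $\sM$ given by $\bigotimes\Lambda_i'$ and by the permutation representation of $J$ on $Q/J^1$. Finally, $\Delta=\St_\sL/\St_\sM$ is on $T$ the product of the characters $\Delta_i$ of Lemma~\ref{lem:Delta}.

\begin{lem}\label{lem:formula}
We have $\sigmabar_\tau=\Rbar_{T'}(\Ind_T^{T'}(\theta X\Delta))$.
\end{lem}

\begin{proof}
The reduction of $\Ind_J^{JQ}\Lambda$ has Brauer character $X\cdot R_T^\sM(\theta)$. By \eqref{eq:St}, on semisimple elements of $\sL$ we have
\[
\St_\sL\cdot\Ind_\sM^\sL\bigl(X\cdot R_T^\sM(\theta)\bigr)=\Ind_T^\sL(\theta X\Delta)=\St_\sL\cdot R_{T'}^\sL\bigl(\Ind_T^{T'}(\theta X\Delta)\bigr).
\]
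Cancel $\St_\sL$ and induce parabolically to $\GL_n(k)$.
\end{proof}

\begin{lem}\label{lem:link}
If $i\ne j$ and $\tau_i\oplus\tau_j$ is wild, then $\fj_{ij}\ne\fP_{ij}$ or $\fj_{ji}\ne\fP_{ji}$.
\end{lem}

\begin{proof}
Suppose that both are equalities. Choose a basis $b_1,\dots,b_m$ of $V_i\oplus V_j$ adapted to the lattice chain, with each vector in $V_i$ or in $V_j$. By starting the period at a suitable point, we can arrange that $b_1\in V_i$ and $b_m\in V_j$.

Let $b_a$ and $b_{a'}$ lie in different summands. Then $\ker\Lambda$ contains the elementary matrices $1+xE_{aa'}$, for $x\in\cO_K$ if $a<a'$ and for $x\in\varpi\cO_K$ if $a>a'$. Taking commutators through the index $1$ or $m$, we find $1+\varpi\cO_KE_{aa'}\subset\ker\Lambda$ for all $a\ne a'$. The $\SL_2$ calculation for indices in different summands gives all diagonal matrices in $K(1)\cap\SL_m(K)$. So $\ker\Lambda$ contains $K(1)\cap\SL_m(K)$.

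Hence $\pi_i\otimes\pi_j$ has a vector on which $K(1)\times K(1)$ acts through a character of the determinant of $V_i\oplus V_j$. After twisting by one and the same character, $\pi_i$ and $\pi_j$ have depth zero, and so have tame parameters. Thus $\tau_i\oplus\tau_j$ is not wild.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types}]
The group $k^\times$ acts on $\theta X\Delta$ by $\nu$. If $\theta X\Delta$ is full, then the conclusion of (1) follows from Lemma~\ref{lem:formula}, positivity and \eqref{eq:all}.

\emph{Suppose that $\ell\ge2$.} Put $\fr=\fJ\cap\fP$, so that $J^1\subset1+\fr\subset Q$. An element $t\in T$ has order prime to $p$, so its number of fixed points on $Q/J^1$ is
\[
[Q^t:(J^1)^t]=\#(\fP/\fr)^t\cdot\#\bigl((1+\fr)/J^1\bigr)^t .
\]
Therefore the permutation character of $\bigoplus_{i\ne j}\fP_{ij}/\fj_{ij}$ is a tensor factor of $X|_T$.

Join $i\ne j$ by an edge if $\tau_i\oplus\tau_j$ is wild. Being equal or not joined is an equivalence relation, and it has at least two classes because $\tau$ is wild. So the graph is connected. For each edge, after possibly interchanging $i$ and $j$, Lemma~\ref{lem:link} gives a simple $(\fj_{ii},\fj_{jj})$-subbimodule of $\fP_{ij}/\fj_{ij}$. It is a summand of $\Hom_k(W_j,W_i)$, and is all of it if $f_i=1$ or $f_j=1$. Choose $x_{ij}\ne0$ in it, of rank one in the latter case.

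Let $H\subset T$ be the stabiliser of all the $x_{ij}$. It is enough to show that $\Delta|_H$ is full. If $t\in H$, then $t_ix_{ij}=x_{ij}t_j$, so $t_i=t_j$ as soon as either lies in $k^\times$. By connectedness, $H/k^\times$ embeds in every $T_i/k^\times$. There are three cases.
\begin{itemize}
\item Some $f_i=1$. For an edge at $i$, each $t\in H$ preserves the image of a map of rank one. A coordinate of $t$ then has an eigenvalue in $k$, so lies in $k^\times$. Thus $H=k^\times$.
\item Some $f_i>1$ with $d_i\ge3$. Then $\Delta_i$ is full on $T_i$, hence on $H$.
\item All $f_i=d_i=2$. Then $\Delta_1$ and $\Delta_2$ each have a factor $D$. These two factors agree on $H$, taking the value $q$ on $k^\times$ and $-1$ elsewhere. Their product is full.
\end{itemize}

\emph{Suppose that $\ell=1$}, and drop the index. As $\tau$ is wild, $ef>1$. By Lemma~\ref{lem:Delta}, $\Delta$ is full unless $d=2$ and $(e,f,m)$ is $(2,1,2)$ or $(1,2,1)$. In these cases $\Delta=D$.

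Put $Y=\theta X|_T$, and let $Y'$ be its conjugate under $t\mapsto t^q$. By invariance under the Weyl group, Lemma~\ref{lem:formula} also holds with $Y'$ in place of $Y$. So we are done if $(Y+Y')D$ is full. This is the case unless $Y$ is a multiple of a single character fixed by $t\mapsto t^q$. That cannot happen if $m=2$, since $X|_T$ is then invariant and $\theta$ is not.

There remains the case $n=2$, $E=K_2$. Here $\tau=\chi\oplus\chi'$ comes from a character $\chi$ of $K_2^\times$. Let $c\ge1$ be the Swan conductor of $\chi'/\chi$. Up to twist the type is described in \cite[\S\S19, 20, 34]{BH}; in particular $Q=K(1)$ and $J^1=(1+\varpi\cO_{K_2})K(\lfloor(c+1)/2\rfloor)$. If $c\ge3$, then $T$ acts nontrivially on $Q/J^1$. If $c=2$, then $\Lambda$ has dimension $q$ and trace $-\chi(t)$ at $t\in T\smallsetminus k^\times$. In both cases $Y$ has two distinct constituents.

If $c=1$, then $J^1=Q$ and $Y=\chi|_T$. This is invariant precisely when $\tau$ is exceptional. In that case $YD=\Ind_{k^\times}^T\nu-Y$, so \eqref{eq:all} gives
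\[
\sigmabar_\tau=q^{-1}\Ind_{k^\times}^{\GL_2(k)}\overline\nu-\overline{\St}_\xi+\overline\xi\circ\det ,
\]
which proves (2).
\end{proof}

\section{Changing the type by global methods}\label{sec:global}

\subsection{Patching at an induced representation}
Let $\rbar$ be upper triangular. Write $\rbar_s$ for the representation over $\F[s]$ obtained by multiplying the $(i,j)$ entry by $s^{j-i}$. Thus $\rbar_1=\rbar$, and $\rbar_0$ is diagonal. We use the same notation over $\cO$. Let $R^{\lambda,\tau}$ be the potentially semistable lifting ring of $\rbar_0$ of type $(\lambda,\tau)$.

\begin{lem}\label{lem:curve}
If the lift $\rbar_s$ of $\rbar_0$ comes from a map $R^{\lambda,\tau}\to\F[[s]]$, then $\rbar$ has a de Rham lift of type $(\lambda,\tau)$.
\end{lem}

\begin{proof}
The representation $\rbar_s$ has finite image, so it defines a morphism $\mathbb A^1_\F\to\cX_n$. The preimage of the closed substack of (X2) contains $\Spec\F[s]/s^m$ for all $m$. It is therefore the whole line, and contains $s=1$.
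\end{proof}

If $r$ is generic ordinary with diagonal characters $\chi_i$, let $I(r)$ be the smooth induction of $\bigotimes_i\WD(\chi_i)|_{\cO_K^\times}$ from the upper triangular subgroup to $\GL_n(\cO_K)$.

\begin{prop}\label{prop:patch}
Let $r$ be a generic ordinary lift of $\rbar$ of Hodge type $\lambda$. Let $\Sigma$ be a finite set of finite-dimensional smooth representations of $\GL_n(\cO_K)$. There is a positive $\mu:\mathcal R\to\Z$ such that, for $\sigma\in\Sigma$:
\begin{enumerate}
\item if $\Hom(\sigma,I(r))\ne0$, then $\mu(\sigmabar)>0$;
\item if $\sigma$ is typical for an inertial type $\tau$ and $\mu(\sigmabar)>0$, then $\rbar$ has a de Rham lift of type $(\lambda,\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the induced representation.}
Fix a prime $N>\max(p,n+1)$. Choose $\zeta\in\Fpbar^\times$ whose order is a prime greater than $n$ and does not divide the order of any $\chibar_i(\varpi)$. Choose crystalline characters $\chi_{n+1},\dots,\chi_N$ with $\chibar_j(\varpi)=\zeta$, so that the weights of $\chi_1,\dots,\chi_N$ are strictly increasing for each $\kappa$.

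Let $F^+$ be totally real, with a place $v$ such that $F_v^+\cong K$. Let $F/F^+$ be a quadratic CM extension in which the places above $p$ split. For a split place $u$ of $F^+$, we fix a place $\tilde u$ of $F$ above it. Let $F'$ be the compositum of $F$ with a cyclic extension of $F^+$ of degree $N$ in which the places above $p$ split.

By \cite[Lem.~A.2.5]{BLGGT} there is a de Rham character $\Theta$ of $G_{F'}$ with $\Theta\Theta^c=\eps^{1-N}$, which agrees on inertia with $\chi_1,\dots,\chi_N$ at the $N$ places above $\tilde v$, and for which $\rho=\Ind_{G_{F'}}^{G_F}\Theta$ has regular weights. Let $v'\nmid p$ be a place of $F^+$ that splits completely in $F'(\zeta_p)$ and above which $\Theta$ is unramified. Multiplying $\Theta$ by $\phi/\phi^c$, for a finite order character $\phi$ with prescribed local components \cite[Lem.~4.1.1]{CHT}, we arrange that
\begin{itemize}
\item $\rho|_{G_{F_{\tilde v}}}=\bigoplus_{i=1}^N\chi_i\psi_i$, with the $\psi_i$ unramified of trivial reduction, and
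\item $\rhobar(\mathrm{Frob}_{\tilde v'})$ has distinct eigenvalues.
\end{itemize}
Now make a totally real base change, linearly disjoint from $F'$, in which $v'$ and the places above $p$ split \cite[Lem.~4.1.2]{CHT}. In this way we also arrange that $F/F^+$ is unramified at all finite places, and that $\rho$ ramifies only at split places.

The group $H=\rhobar(G_{F(\zeta_p)})$ has order prime to $p$, so it equals $\rhobar(G_{F(\zeta_{p^m})})$ for all $m\ge1$. It contains a diagonal matrix with distinct entries. As $N>p$, it also contains non-diagonal elements, and these have characteristic polynomials of the form $X^N-a$. Hence
\begin{equation}\label{eq:span}
\text{the powers of the regular semisimple elements of $H$ span $M_N(\F)$.}
\end{equation}
In particular $H$ acts absolutely irreducibly.

\emph{Step 2: automorphic forms.}
As $N$ is odd, there is a unitary group $G$ in $N$ variables for $F/F^+$, compact at infinity and quasi-split at all finite places. At split places we identify $G(F_u^+)$ with $\GL_N(F_{\tilde u})$. By automorphic induction \cite{AC} and descent \cite[Thm.~5.4]{Lab}, $\rho$ comes from an automorphic representation $\pi^0$ of $G$ that is unramified at the inert places.

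Let $S$ consist of $v'$, the places above $p$, and those where $\rho$ ramifies. Choose a level $U=\prod U_u$, hyperspecial outside $S$, such that $(\pi^0)^U\ne0$, the image of $U_{v'}$ in $\mathrm{PGL}_N$ is torsion free, and
\[
U_v=\Bigl\{g\in\GL_N(\cO_K):g\equiv\begin{pmatrix}1_n&*\\0&1_{N-n}\end{pmatrix}\bmod\varpi^c\Bigr\}.
\]
Here $c\ge1$ is so large that the members of $\Sigma$ factor through $\Gamma=\GL_n(\cO_K/\varpi^c)$, and the $\WD(\chi_i)$ have conductor at most $c$.

Let $\cA(U)$ be the $\cO$-module of algebraic automorphic forms of level $U$ with the weight and central character of $\pi^0$ (see \cite[\S2]{Ger}). The group $\Gamma$ acts on it through the upper left block. By \cite[Cor.~5.3]{Lab} and \cite[Thm.~2.1.1]{BLGGT}, each $\pi$ of this weight and central character has a Galois representation $\rho_\pi$ with $\rho_\pi^c\cong\rho_\pi^\vee\eps^{1-N}$. It has the same determinant and weights as $\rho$, it is unramified at the places prime to $p$ where $\pi$ is, and
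\[
\WD(\rho_\pi|_{G_{F_{\tilde u}}})^{\sss}\cong\rec(\pi_u|\det|^{(1-N)/2})^{\sss}
\]
at all split places $u$. If $\rhobar_\pi\cong\rhobar$, then the base change of $\pi$ is cuspidal, so $\pi_v$ is generic. We consider only such $\pi$.

\emph{Step 3: the ordinary part.}
Let $h_\kappa$ be the sum of the elements of $\HT_\kappa(r)$, and put
\[
\mathsf U=q^{n(n-1)/2}\prod_\kappa\kappa(\varpi)^{-h_\kappa}\cdot[U_v\diag(\varpi1_n,1_{N-n})U_v].
\]
Up to a unit this is the usual normalisation by the lowest weight. So $\mathsf U$ preserves $\cA(U)$, and it commutes with $\Gamma$. Let $\pi_v^\ord\subset\pi_v^{U_v}$ be the sum of its generalised eigenspaces for the eigenvalues that reduce to $\det\rbar(\varpi)$.

The generic representation $\pi_v$ is induced from an essentially square-integrable one. By the geometric lemma, its normalised Jacquet module for $\GL_n\times\GL_{N-n}$ is, in the Grothendieck group, a sum of terms $\pi_1\otimes\pi_2$ with both factors again so induced. The part of $\pi_v^{U_v}$ where $\mathsf U$ is invertible maps isomorphically onto the $K(c)\times K(c)$-invariants of the Jacquet module. On the term $\pi_1^{K(c)}\otimes\pi_2^{K(c)}$, the eigenvalue of $\mathsf U$ is
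\[
\det D(\varpi)\prod_\kappa\kappa(\varpi)^{-h_\kappa},\qquad D=\rec(\pi_1|\det|^{(1-N)/2})^{\sss}.
\]
If this is a unit, Lemma~\ref{lem:slopes} gives $\rho'\subset\rho_\pi|_{G_K}$ of Hodge type $\lambda$ with $\WD(\rho')^{\sss}\cong D$, and the eigenvalue is $\det\rho'(\varpi)$. We deduce the following.
\begin{itemize}
\item[(a)] $\langle\pi_v^\ord,R_T(\theta)\rangle_\Gamma\ge0$ for all $T$ and $\theta$, by Lemma~\ref{lem:pos}.
\item[(b)] $(\pi_v^0)^\ord$ contains $I(r)^{K(c)}$, from the term attached to $\chi_1\psi_1,\dots,\chi_n\psi_n$.
\item[(c)] If $\sigma$ is typical for $\tau$ and $\Hom_\Gamma(\sigma,\pi_v^\ord)\ne0$, then $\rho_\pi|_{G_K}$ has a saturated subrepresentation of type $(\lambda,\tau)$ lifting the summand $\rbar_0$ of $\rhobar|_{G_K}$.
\end{itemize}
For (c), note that the reduction of $\rho'$ has determinant $\det\rbar(\varpi)$ at $\varpi$. By the choice of $\zeta$, it involves no $\chibar_j$ with $j>n$.

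\emph{Step 4: deformation rings.}
Extend $\rho$ to a homomorphism from $G_{F^+}$ to the group $\cG_N$ of \cite[\S2.1]{CHT}. We consider lifts of $\rhobar$ that agree with $\rho$ in $\cG_N/\SL_N$, up to conjugation by the formal group of $\SL_N$. They are controlled by the module $\fg$ of matrices of trace zero. As $p\nmid N$, this module is self-dual, and $\fg^H=0$.

Let $t=\dim H^1(G_{F^+,S},\fg(1))$ and $m\ge1$. There is a set $Q$ of $t$ places $u\notin S$, split in $F(\zeta_{p^m})$, such that each $\rhobar(\mathrm{Frob}_{\tilde u})$ has distinct eigenvalues and no nonzero class in $H^1(G_{F^+,S},\fg(1))$ vanishes at all $u\in Q$. Indeed, let $F_m$ be the extension of $F(\zeta_{p^m})$ cut out by $\rhobar$. Then $H^1(F_m/F^+,\fg(1))=0$, because the normal subgroup $H$ has order prime to $p$ and no invariants. So a cocycle $\phi$ with nonzero class has $\phi(\gamma)\ne0$ for some $\gamma\in G_{F_m}$. By \eqref{eq:span} there is $g\in G_{F(\zeta_{p^m})}$, with $\rhobar(g)$ regular semisimple, such that $\phi(\gamma)\notin(g-1)\fg$. One of $\phi(g)$, $\phi(\gamma g)$ then lies outside $(g-1)\fg$, and we apply the Chebotarev density theorem.

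For $u\in S$, let $R_u$ be the reduced $\cO$-flat lifting ring of $\rhobar|_{G_{F_{\tilde u}}}$ with determinant $\det\rho$. If $u\mid p$, we require the lifts to be de Rham, with the weights of $\rho$, and with inertial type among the finitely many types of representations having $U_u$-fixed vectors. By \cite[Thm.~3.3.4]{Kis08} and \cite[\S1.3]{BLGGT}, the ring $R^{\mathrm{loc}}=\widehat\bigotimes_{u\in S}R_u$ has dimension
\[
1+\#S\,(N^2-1)+[F^+:\Q]N(N-1)/2 .
\]
We take $\cO$ so large that the components of the $R_u$ are geometrically irreducible.

Let $R_Q$ be the universal ring for deformations unramified outside $S\cup Q$. Framing at $S$ gives a ring $R_Q^\square\cong R_Q[[z]]$, where $z$ stands for $\#S\,(N^2-1)$ variables. Its tangent space over $R^{\mathrm{loc}}$ has dimension $h^1_{\mathcal L}+\sum_{u\in S}h^0(F_u^+,\fg)$. Here $\mathcal L$ is the Selmer condition that is zero at $S$ and unrestricted at $Q$ and at infinity. The dual Selmer group vanishes by the choice of $Q$.

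In the Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW}, each $u\in Q$ contributes $h^1-h^0=N-1$. At an infinite place, complex conjugation acts by $X\mapsto-A\,{}^t\!XA^{-1}$, and $A$ is symmetric since $N$ is odd. The cocycles are the $X\in\fg$ with $XA$ symmetric. So this place contributes
\[
h^1-h^0=\dim Z^1-\dim\fg=\bigl(N(N+1)/2-1\bigr)-(N^2-1)=-N(N-1)/2 ,
\]
also when $p=2$. Therefore $R_Q^\square$ is a quotient of the power series ring $R_\infty$ over $R^{\mathrm{loc}}$ in $t(N-1)-[F^+:\Q]N(N-1)/2$ variables. Setting $S_\infty=\cO[[\Z_p^{t(N-1)}]][[z]]$, we have
\begin{equation}\label{eq:dim}
\dim R_\infty=\dim S_\infty .
\end{equation}

\emph{Step 5: patching.}
Order the Frobenius eigenvalues at each $u\in Q$. Let $\Delta_Q$ be the largest $p$-quotient of $\prod_{u\in Q}(k(u)^\times)^N/k(u)^\times$. It is a quotient of $\Z_p^{t(N-1)}$ by a subgroup of $p^m\Z_p^{t(N-1)}$. Let $U_Q\subset U$ be the kernel of the map to $\Delta_Q$ from the subgroup of Iwahori level at $Q$. By the choice of $U_{v'}$, the arithmetic stabilisers are trivial modulo the centre. Hence $\cA(U_Q)$ is free over $\cO[\Gamma\times\Delta_Q]$.

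Let $\cA_Q$ be the direct summand obtained by localising at the unramified Hecke eigenvalues of $\rhobar$, at the eigenvalue $\det\rbar(\varpi)$ of $\mathsf U$, and at the eigenvalues of the standard commuting operators at $Q$ given by the orderings. Its unramified Hecke algebra is reduced and $\cO$-flat. By Carayol's theorem it carries a lift of $\rhobar|_{G_F}$, and a matrix $A$, unique up to scalars, expressing conjugate self-duality. We have ${}^t\!A=aA$ with $a^2=a^N=1$, so $A$ is symmetric. As $p\nmid N$, we can scale $A$ to have the same reduction and determinant as for $\rho$. Thus $R_Q$ acts on $\cA_Q$.

At $u\in Q$, every lift of $\rhobar$ is a sum of characters with distinct reductions. So $\pi_u$ is an irreducible principal series, and the localisation selects one line in it. The group $\Delta_Q$ acts on these lines through the restrictions of the characters to inertia, hence through $R_Q$. In particular $\cA_Q^{\Delta_Q}[1/p]\cong\cA_\varnothing[1/p]$, so the rank of $\cA_Q$ over $\cO[\Delta_Q]$ does not depend on $Q$.

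Choose such a $Q$ for each $m$, and put $M_m=\cA_Q[[z]]$. The usual diagonal argument gives a finitely generated projective $S_\infty[\Gamma]$-module $M_\infty$ with a commuting action of $R_\infty$. Modulo each open ideal of $S_\infty$, it agrees with $M_m$ for all large $m$ in a subsequence. The image $\mathbb T$ of $R_\infty$ in $\End M_\infty$ contains $S_\infty$ and is finite over it.

For a representation $\sigma$ of $\Gamma$ with a stable $\cO$-lattice $\sigma^\circ$, put $M_\infty(\sigma)=\Hom_\Gamma(\sigma^\circ,M_\infty)$, and define $M_m(\sigma)$ likewise. The module $M_\infty(\sigma)$ is finite free over $S_\infty$, and its formation commutes with base change. By \eqref{eq:dim}, its support is a union of irreducible components of $\Spec R_\infty$.

The representation $\rho$ gives points $x_m:R_\infty\to\cO$. If $\sigma\in\Sigma$ and $\Hom(\sigma,I(r))\ne0$, then (b) gives surjections $M_m(\sigma)\to\cO$ on which $R_\infty$ acts through $x_m$. Passing to a further subsequence, we obtain a point $x_\infty$ in the support of each such $M_\infty(\sigma)$. Its restriction to $R_v$ is a conjugate of $\bigoplus\chi_i\psi_i$.

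\emph{Step 6: the functional.}
A point of $\Spec R_v[1/p]$ whose Weil--Deligne representation $D$ satisfies $\Hom(D,D(1))=0$ is a regular point \cite[Thm.~1.2.7]{All}. Fixing the determinant is harmless here, as $p\nmid N$. This applies to $\bigoplus\chi_i\psi_i$, because $\Theta$ is pure. Let $Z$ be the unique component of $\Spec R_v$ through this point. It is stable under conjugation.

Then $Z$ contains the irreducible family of all $\bigoplus\chi_i\psi_i'$, with $\psi_i'$ unramified of trivial reduction and $\prod\psi_i'=\prod\psi_i$. Since $r$ is generic and $N-n\ge2$, this family has a member with $\psi_1'=\dots=\psi_n'=1$ that again satisfies $\Hom(D,D(1))=0$. So $Z$ also contains the irreducible family $r_s\oplus\bigoplus_{j>n}\chi_j\psi_j'$ over $\cO[[s]]$, which passes through that member.

Let $\fp$ be the kernel of the map $R_\infty\to R_v/\varpi_\cO\to\F[[s]]$ given by the closed point of the other factors and by $\rbar_s\oplus\bigoplus_{j>n}\chibar_j$. The components of $\Spec R_\infty$ are products of components of its factors \cite[Lem.~3.3]{BLGHT}. So every component through $x_\infty$ contains $\fp$. We may assume that $\Sigma$ contains a constituent of $I(r)$, and then $\fp\in\Spec\mathbb T$. Put $\fq=\fp\cap S_\infty$, with residue field $k(\fq)$, and define
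\[
P=(M_\infty\otimes_{S_\infty}k(\fq))_\fp,\qquad\mu(V)=\dim_{k(\fq)}\Hom_\Gamma(V,P).
\]
The module $P$ is a summand of a projective $k(\fq)[\Gamma]$-module, so $\mu$ defines a homomorphism on $\mathcal R$. By Nakayama's lemma, $\mu(\sigmabar)>0$ if and only if $\fp$ lies in the support of $M_\infty(\sigma)$. This proves (1).

For (2), note that $\rbar_0$ has no constituent in common with $\bigoplus_{j>n}\chibar_j$. So the lifts with a $G_K$-stable submodule that is a direct summand lifting $\rbar_0$ are represented by a quotient $R_v'$ of $R_v$. Writing this submodule as a graph over the first $n$ coordinates makes $R_v'$ an algebra over the lifting ring of $\rbar_0$. Let $R_v^\tau$ be its base change to the quotient $R^{\lambda,\tau}$. The image of $R_\infty$ in $\End M_m(\sigma)$ is reduced and $\cO$-flat, so by (c) the action of $R_v$ factors through $R_v^\tau$. The same then holds for $M_\infty(\sigma)$. If $\mu(\sigmabar)>0$, the map $R_v\to\F[[s]]$ factors through $R_v^\tau$, and Lemma~\ref{lem:curve} applies.

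It remains to prove positivity. Choose $f\in\fp$ outside the other primes of $\mathbb T$ above $\fq$. Let $C_\sigma\in S_\infty[X]$ be its characteristic polynomial on $M_\infty(\sigma)$. Then $\mu(\sigmabar)$ is the order of vanishing of $C_\sigma\bmod\fq$ at $X=0$. Write $R_T(\theta)=\sigma_1-\sigma_2$ with genuine representations $\sigma_i$.

At each $\Qpbar$-point of $\cO[\Delta_Q][[z]]$, the fibre of $M_m$ is a sum of $\Gamma$-modules $\pi_v^\ord$, on each of which $f$ is a scalar. By (a), the characteristic polynomial of $f$ on $M_m(\sigma_2)$ divides that on $M_m(\sigma_1)$ at every such point. These polynomials are monic and the ring is reduced and $\cO$-flat, so the divisibility holds over $\cO[\Delta_Q][[z]]$. In the limit $C_{\sigma_2}$ divides $C_{\sigma_1}$, and $\mu(\sigmabar_1)\ge\mu(\sigmabar_2)$.
\end{proof}

\subsection{Lifts of wild type}

\begin{thm}\label{thm:main}
Let $\tau$ be wild. Then $\rbar$ has a de Rham lift of type $(\lambda,\tau)$ if and only if it is compatible with $(\lambda,\tau)$ and $(\rbar,\lambda,\tau)$ is not exceptional. If $\tau$ is multiplicity free, any such lift is potentially crystalline.
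\end{thm}

\begin{proof}
The last assertion holds because monodromy is nilpotent and commutes with $\tau$. The conditions are necessary by Proposition~\ref{prop:tres}(2).

Let $\rbar$ be compatible and maximally nonsplit. Let $r$ be any generic ordinary lift of Hodge type $\lambda$; one exists by Corollary~\ref{cor:ord}. By compatibility, $k^\times$ acts on $I(r)$ by $\nu$. Apply Proposition~\ref{prop:patch} with $\Sigma$ containing $\sigma_\tau$, a constituent of $I(r)$, and all irreducible representations of $\GL_n(k)$. The resulting $\mu$ is nonzero on a Serre weight of central character $\overline\nu$.

If $\tau$ is not exceptional, then $\mu(\sigmabar_\tau)>0$ by Proposition~\ref{prop:types}(1), so $\rbar$ has a lift of type $(\lambda,\tau)$. By (X1) and (X2), so does every compatible representation.

Now let $\tau$ be exceptional, and suppose that our maximally nonsplit $\rbar$ has no lift of type $(\lambda,\tau)$. We show that the triple is exceptional. By Proposition~\ref{prop:types}(2), $\overline{\St}_\xi$ is the unique Serre weight of central character $\overline\nu$ on which $\mu$ is nonzero. Then $r$ cannot have tame type. Otherwise $I(r)$ would contain a character or an irreducible principal series of $\GL_2(k)$, and the projective module $\overline{\St}_\xi$ occurs in the reduction of neither.

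However, $r$ can be chosen of tame type if $\lambda_{\kappa,1}\ne\lambda_{\kappa,2}$ for some $\kappa$, by Lemma~\ref{lem:ord}. The same is true if $\rbar$ is not tr\`es ramifi\'ee, by \cite[Prop.~2.1.10]{GHLS}. So after twisting $\lambda=0$, and $\rbar$ is tr\`es ramifi\'ee. Extend $\xi$ to a finite order character of $G_K$. As $\St_\xi$ is typical for $\xi\oplus\xi$, the representation $\rbar\otimes\overline\xi{}^{-1}$ has a semistable lift of Hodge type $0$. This lift is not crystalline, by Proposition~\ref{prop:tres}(1), so it is an unramified twist of an extension of $\eps^{-1}$ by $1$. Hence $I_K$ acts on the stable line of $\rbar$ by $\overline\xi=\chibar$, and the triple is exceptional.

If $\lambda_{\kappa,1}\ne\lambda_{\kappa,2}$ for some $\kappa$, we now conclude by (X1) and (X2). Otherwise take $\lambda=0$. Tr\`es ramifi\'ee representations are maximally nonsplit, so they have been dealt with. Any other compatible $\rbar$ is peu ramifi\'ee in the sense of \cite{GHLS}, and has a potentially crystalline lift of Hodge type $0$ and tame type \cite[Prop.~2.1.10, Lem.~2.1.12]{GHLS}. By (X2) and Proposition~\ref{prop:tres}(1), it lies on a component of $\cX_{2,\red}$ with no tr\`es ramifi\'ee points. A dense set of points of that component have lifts of type $(0,\tau)$, so $\rbar$ has one too.
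\end{proof}

We finish by showing that ``de Rham'' cannot in general be replaced by ``potentially crystalline''. This is the only proof in which we use the preprint \cite{BLL}.

\begin{prop}\label{prop:counter}
Let $K=\Qp$ with $p$ sufficiently large. Let $\chi$ be a faithful character of $(\Z/p^2)^\times$, and $\tau=\chi\oplus1\oplus1$. Then some $\rbar=\omega^a\oplus\omega^b\oplus\omega^c$ that is compatible with $(0,\tau)$ has no potentially crystalline lift of this type.
\end{prop}

\begin{proof}
Write $\sigma^{\mathrm{cr}}(\tau')$ for the representation attached to $\tau'$ and zero monodromy by the inertial local Langlands correspondence. By \cite[Thm.~1.3]{BLL}, there are closed sets $Z_V\subset\cX_{3,\red}$, indexed by Serre weights, with the following property. For every $\tau'$, the $\rbar$ with a potentially crystalline lift of type $(0,\tau')$ form the union of the $Z_V$ with $V$ occurring in $\sigmabar^{\mathrm{cr}}(\tau')$.

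The representation $\sigma^{\mathrm{cr}}(\tau)$ is induced from the character $\chi\otimes1$ of a maximal parabolic subgroup of $\GL_3(\Z/p^2)$. Its reduction is therefore parabolically induced from $(\chibar\otimes1)\otimes\Fpbar[k^2]$. Separating the two orbits on $k^2$, we see that its constituents lie in the $p-1$ principal series attached to the triples $(\chibar\psi,\psi^{-1},1)$. These have length bounded independently of $p$, by Jantzen's formula \cite[\S5]{Her}. None contains a twist of the Steinberg weight, as $\chibar\ne1$.

Apply \eqref{eq:all} to $T=k_3^\times$. Each $R_T(\theta)$ is either cuspidal, or a twist of $1+\St$ minus an irreducible representation. So a Serre weight that is not a twist of $\overline\St$ occurs in the reduction of a cuspidal representation or of a character. These have the form $\sigma^{\mathrm{cr}}(\tau')$ with $\tau'$ tame.

The locus for $\tau$ is thus covered by the loci for $O(p)$ tame types. By \cite[Thm.~3.3.13]{EGH}, for a fixed tame type only boundedly many powers of $\omega$ occur in reductions of representations of Hodge type $0$. So only $O(p)$ of the representations $\omega^a\oplus\omega^b\oplus\omega^c$ have a potentially crystalline lift of type $(0,\tau)$, whereas at least $(p-1)^2/6$ of them are compatible.
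\end{proof}

\end{document}
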